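\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[unicode]{hyperref}

\newcommand\R{\mathbb R}
\newcommand\x{\mathbf x}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\pin{\varphi_{\mathrm{in}}}
\newcommand\pout{\varphi_{\mathrm{out}}}
\DeclareMathOperator\sech{sech}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\title[Self-Shrinkers of Exponentially Large Index]{Embedded Self-Shrinkers Whose Index Is Exponential in Their Genus}
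\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mean curvature flow, self-shrinkers, Morse index, gluing}
\subjclass[2020]{53E10}

\begin{document}

\begin{abstract}
  The index of a self-shrinker counts the unstable directions of the mean curvature flow singularity that it models. Self-shrinkers are minimal surfaces for a Gaussian metric, and in a closed three-manifold the index of a minimal surface is at most linear in its genus and area. We show that no bound of this kind holds for self-shrinkers, even embedded ones.

  For every large $g$, we construct exponentially many closed embedded self-shrinkers of genus $g$ in $\R^3$. Their entropy tends to $2$, while their index and their diameter grow exponentially in $g$. In the other direction, we bound the index of every closed orientable self-shrinker in $\R^3$ by a polynomial in its genus, entropy, and maximum radius. We conclude with three open questions.
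\end{abstract}

\maketitle

\section{Introduction}
When one magnifies a singularity of mean curvature flow, one sees a \emph{self-shrinker}, a surface whose evolution is a homothety. Besides the sphere, the cylinder, and the plane, the first embedded example in $\R^3$ was Angenent's torus \cite{a92}. Many others are now known, including families of large genus \cite{iw25,kkm18,km23,k24,sz25}. Very recently, Angenent's torus was shown to be the only embedded self-shrinking torus of revolution \cite{d26,pw26}, and an embedded self-shrinking torus without rotational symmetry was found \cite{p26}.

Colding and Minicozzi \cite{cm12} proved that only the sphere, the cylinder, and the plane are stable. The instability of any other self-shrinker is measured by its \emph{index}, the number of independent variations that decrease the Gaussian area to second order, not counting translations and dilations. One would like to know how large the index can be in terms of the two quantities that the flow controls, namely the genus and the entropy.

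From below, the index is bounded by a linear function of the genus \cite{ai19,irs20,mc15}, and rotationally symmetric tori have index at least three \cite{l16}. From above, Berchenko-Kogan \cite{bk20a} bounded the index of a rotationally symmetric torus explicitly and proposed extending the estimate to general self-shrinkers. His bound involves the entropy, the distance to the axis, and the factor $e^{D^2/4}$, where $D$ is the maximum distance to the origin. Barbosa, Sharp, and Wei \cite{bsw17} have a bound for closed embedded self-shrinkers in terms of genus, entropy, and $D$. See also \cite{jsz21,mmm22} for finiteness results and \cite{bk20b} for numerical ones.

The natural model for an optimal result is the theorem of Ejiri and Micallef \cite{em08}: a closed minimal surface in a closed Riemannian manifold has index at most a constant times the sum of its genus and its area. A self-shrinker is minimal for the metric $e^{-\abs\x^2/4}\delta$ on $\R^3$, and its entropy is proportional to its area in that metric. One might therefore hope to remove $D$ from the bounds above and obtain an estimate that is linear in genus and entropy, at least for embedded surfaces.

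\subsection{Main results} We show that the true growth is at least exponential. Write $F(\Sigma)$ for the entropy, $i(\Sigma)$ for the index, and $D(\Sigma)=\max_\Sigma\abs\x$.

\begin{theorem}\label{thm:main}
  There are constants $c,\gamma_*>0$ and numbers $R_g=e^{(\gamma_*/2+o(1))g}$ with the following property. For every sufficiently large $g$, there are at least $cR_g/g$ pairwise noncongruent closed embedded self-shrinkers $\Sigma\subset\R^3$ of genus $g$ such that, uniformly as $g\to\infty$,
  \begin{equation*}
    F(\Sigma)=2+o(1),\qquad D(\Sigma)=(1+o(1))R_g,\qquad i(\Sigma)\ge R_g.
  \end{equation*}
  Moreover, for each fixed $\eta\in(0,1]$ and all large $g$, the stability operator of $\Sigma$ has at least $\sqrt\eta\,R_g$ eigenvalues below $-1+\eta$.
\end{theorem}

The constant $\gamma_*$ is explicit; see \eqref{eq:gamma}. In particular, no polynomial in the genus and the entropy bounds the index, the diameter, or the number of closed embedded self-shrinkers. To our knowledge, these are the first embedded self-shrinkers in $\R^3$ shown to have superlinear index.

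The large diameter is not an accident, because once the radius is allowed into the estimate, a polynomial bound does hold.

\begin{theorem}\label{thm:upper}
  There is an absolute constant $C$ such that every closed connected orientable immersed self-shrinker $\Sigma\subset\R^3$ of genus $g$ satisfies
  \begin{equation*}
    i(\Sigma)\le6g+CF(\Sigma)D(\Sigma)^4.
  \end{equation*}
\end{theorem}

Theorem \ref{thm:upper} is a short consequence of the comparison theorem in \cite{em08}. Applied to tori of revolution, it removes both the exponential factor and the distance to the axis from the bound in \cite{bk20a}, at the cost of an inexplicit constant. Theorem \ref{thm:main} shows that the exponent $4$ cannot be lowered below $1$. We do not prove a matching exponential upper bound in terms of the genus alone.

\subsection{Outline of this paper} Our surfaces are very wide and very thin discs with $g$ small holes. After the preliminaries in Section \ref{sec:prelim}, we build the central part in Section \ref{sec:core} by joining two copies of a plane with a ring of catenoids. Two-ended self-shrinkers of this shape are due to Ilmanen and White \cite{iw25}, Ketover \cite{k24}, and Shao and Zou \cite{sz25}, and the method is Kapouleas's linearized doubling \cite{k17,km23}. We give a full proof because we need to allow a forcing term. The two sheets are asymptotic to cones $z=\pm\varepsilon r$, where $\varepsilon$ is exponentially small.

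The new part of the construction is in Section \ref{sec:rim}. At the radius $R\approx\sqrt{\pi/\varepsilon}$, the gap between the sheets is the width of a grim reaper that moves at the self-similar speed $R/2$, so we can close up the surface along a rim of length $2\pi R$. We reduce the problem to an equation for the position of the rim, in the manner of \cite{dkw07}. A circular rim suffers from resonances, as in \cite{mm02}, and we have no free parameter with which to avoid them. Instead, we use a rim with exponentially many small waves, which turns out to be nondegenerate without exception. The number of waves is what distinguishes our examples from one another.

In Section \ref{sec:closing}, we join the two parts. In Section \ref{sec:index}, we show that each long enough stretch of the rim carries its own unstable variation, and we prove both theorems. Section \ref{sec:future} lists open questions.

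\section{Preliminaries}\label{sec:prelim}
\subsection{Self-shrinkers and their index}
We write points of $\R^3$ as $\x=(x,z)$, and we let $(r,\theta)$ be polar coordinates for $x\in\R^2$. For a surface with unit normal $\nu$ and mean curvature $H=\operatorname{div}\nu$, we call
\begin{equation*}
  \cH=\tfrac12\langle\x,\nu\rangle-H
\end{equation*}
the \emph{defect}. The surface is a self-shrinker if $\cH=0$. We recall the following from \cite{cm12}. The entropy of a surface is the supremum of $F=\frac1{4\pi}\int e^{-\abs\x^2/4}$ over its translates and dilates, and for a closed self-shrinker it equals $F(\Sigma)$. The second variation of $F$ is given by the \emph{stability operator}
\begin{equation*}
  L=\Delta-\tfrac12\langle\x,\nabla\,\cdot\,\rangle+\abs A^2+\tfrac12,
\end{equation*}
which satisfies $LH=H$. By an eigenvalue of $L$ we mean a number $\lambda$ with $-Lf=\lambda f$ for some $f\ne0$.

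\begin{definition}
  The \emph{index} $i(\Sigma)$ of a closed self-shrinker in $\R^3$ is the number of negative eigenvalues of $L$, minus four for translations and dilations.
\end{definition}

The defect $\cH[u]$ of a graph $z=u(x)$ with the upward normal satisfies
\begin{equation}\label{eq:graph}
  \sqrt{1+\abs{\nabla u}^2}\,\cH[u]=\cM(u):=L_0u-\frac{u_iu_ju_{ij}}{1+\abs{\nabla u}^2},\qquad L_0=\Delta-\tfrac12x\cdot\nabla+\tfrac12.
\end{equation}

\begin{notation}
  The integer $m$ is large and will be the genus. Constants $C,c>0$ do not depend on $m$, and $o(1)$ refers to $m\to\infty$. A quantity is \emph{negligible} if it is $O(e^{-Km})$ for every $K$. An object is \emph{symmetric} if it is invariant under $\theta\mapsto\theta+2\pi/m$, $\theta\mapsto-\theta$, and $z\mapsto-z$. We fix the H\"older exponent $\alpha=\frac14$.
\end{notation}

\subsection{The linearized equation on the plane}
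The eigenfunctions of $L_0$ in $L^2(e^{-r^2/4})$ are Hermite polynomials, and its kernel consists of the linear functions. Thus $L_0$ has an inverse of norm at most $2$ on symmetric functions.

\begin{lemma}\label{lem:plane}
  If $f$ is symmetric and $w=L_0^{-1}f$, then
  \begin{equation*}
    \abs{w(0)}+\sup\frac{\abs{\nabla w}}{\log(2+r)}+\norm{\nabla^2w}_{C^\alpha(\R^2)}\le C\norm f_{C^\alpha(\R^2)}.
  \end{equation*}
\end{lemma}
\begin{proof}
  Since $L_0(2)=1$, we may assume that $f$ has Gaussian mean zero, and we normalize $\norm f_{C^\alpha}=1$. Then $w=-\int_0^\infty e^{t/2}f_t\,dt$, where
  \begin{equation*}
    f_t(x)=\bigl(e^{(1-e^{-t})\Delta}f\bigr)(e^{-t/2}x)
  \end{equation*}
  is the Ornstein--Uhlenbeck evolution of $f$. The integral over $t\le1$ is bounded in $C^{2,\alpha}(\R^2)$ by the usual heat kernel proof of the Schauder estimate \cite{dl95}. For $t\ge1$ we have $\abs{\nabla^kf_t}\le C_ke^{-kt/2}$, and $\nabla f_t(0)=0$ by symmetry. Hence $\abs{\nabla f_t}\le C\min(e^{-t/2},e^{-t}r)$, and $\abs{f_t(0)}\le Ce^{-t}$ because the mean is zero. Integrating in $t$ gives the claim.
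\end{proof}

The radial solutions of $L_0\varphi=0$ are given by Kummer's functions \cite[\S13.2]{dlmf}:
\begin{equation*}
  \pin(r)=M(-\tfrac12,1,r^2/4),\qquad\pout(r)=2U(-\tfrac12,1,r^2/4).
\end{equation*}
The power series $\pin=1-r^2/8-\dotsb$ has negative coefficients after the first, so $\pin$ has one positive zero $r_0<3$. We have $\pout=r+O(r^{-1})$ at infinity, with the corresponding bounds on derivatives, and $\pout\sim\frac2{\sqrt\pi}\log r$ at zero. Therefore
\begin{equation*}
  re^{-r^2/4}(\pin\pout'-\pin'\pout)=\tfrac2{\sqrt\pi}.
\end{equation*}
So $\pout/\pin$ increases from $-\infty$ to $\infty$ on $(0,r_0)$, and it increases to $0$ on $(r_0,\infty)$. It follows that $\pout$ has one zero $r_1<r_0$ and is positive after it. We set
\begin{equation}\label{eq:gamma}
  k(a)=\tfrac{\sqrt\pi}2e^{-a^2/4}\pin(a),\qquad\gamma(a)=k(a)\pout(a),\qquad\gamma_*=\max_{[r_1,r_0]}\gamma>0.
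\end{equation}
Fix $a_*\in(r_1,r_0)$ with $\gamma(a_*)=\gamma_*$. By analyticity, it is a strict local maximum.

\section{Two planes joined by catenoids}\label{sec:core}
\subsection{The Green's function}
Let $a$ lie in a small fixed interval about $a_*$. We call $p=(a,0)$ and its images under the symmetries the \emph{poles}, and we write $\xi=x-p$. Let $\rho$ be the minimum of $1$ and the distance from $x$ to the nearest pole. We write $\abs f_k$ for the $C^{k,\alpha}$ norm of $f$ on a ball of radius $\rho/4$ about the given point, after that ball has been rescaled to unit size. Error terms near the poles are measured in $\abs{\,\cdot\,}_2$.

Let $G$ be the symmetric solution in $L^2(e^{-r^2/4})$ of $L_0G=2\pi\sum_i\delta_{p_i}$, where the sum is over the $m$ poles.

\begin{lemma}\label{lem:green}
  The function $G$ has the following properties, uniformly in $a$.
  \begin{enumerate}
  \item For $\abs\xi\le m^{-2}$,
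    \begin{equation*}
      G=(1+\tfrac a4\xi_1)(\log\rho+\beta_0)+\beta_1\xi_1+O(m^C\rho^{7/4}),
    \end{equation*}
    where $\beta_0(a)=m\gamma(a)+O(\log m)$ and $\beta_1=\frac12\beta_0'$.
  \item For $r\le5$, we have $e^{(a^2-r^2)/8}G=m\psi_\infty(r)+\log\min(1,m\rho)+O(1)$, where $\psi_\infty$ is positive, continuous, independent of $m$, and equal to $\gamma(a)$ at $r=a$.
  \item For $r>a$, the mean of $G$ over $\theta$ is $mk(a)\pout(r)$.
  \item We have $\abs{\nabla G}\le m^C\rho^{-1}\log(2+r)$ and $\abs{\nabla^2G}_0\le m^C\rho^{-2}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  By the Wronskian identity, the mean of $G$ over $\theta$ is
  \begin{equation*}
    \bar G=\tfrac{\sqrt\pi}2\,m\,e^{-a^2/4}\pin(\min(r,a))\,\pout(\max(r,a)),
  \end{equation*}
  whose derivative jumps by $m/a$ at $r=a$. This proves (3).

  Let $\psi=e^{(a^2-r^2)/8}G$ and $m\psi_\infty=e^{(a^2-r^2)/8}\bar G$. Then
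  \begin{equation*}
    (\Delta+1-r^2/16)\psi=2\pi\textstyle\sum_i\delta_{p_i}.
  \end{equation*}
  In complex notation, let $\ell=\log\abs{x^m-a^m}-m\log\max(r,a)$. We have $\ell=\log\min(1,m\rho)+O(1)$, and $\Delta\ell$ is the singular part of $\Delta(\psi-m\psi_\infty)$. Let $\chi$ be a radial cutoff that equals $1$ for $r\le3$ and vanishes for $r\ge4$. Applying $\Delta+1-r^2/16$ to $\psi-m\psi_\infty-\chi\ell$ gives a symmetric function that is supported in $r\le4$ and bounded in $L^8$. The $L^2$ bound for the inverse and local $W^{2,8}$ estimates then show that $\psi-m\psi_\infty-\chi\ell$ is bounded in $C^{1,3/4}$ on compact sets. This proves (2).

  The function $\psi_\infty-\log\max(r,a)$ is $C^{1,1}$, so near $p$ we obtain
  \begin{equation*}
    \psi=\log\rho+\beta_0+\beta_1\xi_1+O(m^C\rho^{7/4}),
  \end{equation*}
  with $\beta_0$ as stated. There is no $\xi_2$ term by symmetry, and Schauder estimates control the derivatives of the remainder. Multiplying by $e^{(r^2-a^2)/8}=1+\frac a4\xi_1+O(\rho^2)$ gives the expansion in (1).

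  Let $\psi_a$ indicate the dependence on $a$. By Green's identity, the function $\psi_a(a',0)-\log\abs{a-a'}$ is symmetric in $(a,a')$. On the diagonal, its value is $\beta_0$ and its $a'$ derivative is $\beta_1$. Hence $\beta_0'=2\beta_1$. Finally, (4) follows from Schauder estimates for $r\le5$ and from Lemma \ref{lem:plane} applied to $(1-\chi)G$.
\end{proof}

\subsection{The parameters}
Let
\begin{equation*}
  \mu_1(a)=\beta_1+\tfrac a8=\tfrac12\bigl(\beta_0+\tfrac18a^2\bigr)'.
\end{equation*}
Since $\beta_0/m\to\gamma$ uniformly, the mean value theorem gives points on the left and on the right of $a_*$, at distance $o(1)$ from it, where $\mu_1>1$ and $\mu_1<-1$, respectively. Between them, choose an interval $[a_-,a_+]$ on which $\abs{\mu_1}\le1/m$ and such that $\mu_1(a_\pm)=\mp1/m$. Our first two parameters are
\begin{equation*}
  a\in[a_-,a_+],\qquad\mu_0\in[-\tfrac1m,\tfrac1m].
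\end{equation*}
They determine a neck size and a slope,
\begin{equation*}
  \tau=2e^{\mu_0-\beta_0(a)}=e^{-(\gamma_*+o(1))m},\qquad\varepsilon=\tau mk(a).
\end{equation*}
Both vary only by a factor $1+o(1)$ as the parameters vary, because $\beta_0+a^2/8$ has derivative $O(1/m)$ on $[a_-,a_+]$. Let $R_m$ be the value of $\sqrt{\pi/\varepsilon}$ at $(a,\mu_0)=(a_-,0)$. Then $R_m=e^{(\gamma_*/2+o(1))m}$.

Our third parameter is a forcing term $h\in\cK$. Here $\cK$ is the set of symmetric functions supported in $R_m/2\le r\le2R_m$ with $\norm h_{C^{6,\alpha}}\le e^{-m^2/4}$. We give $\cK$ the $C^6$ topology, in which it is compact and convex.

\subsection{An approximate solution}
For $y\in\R^3$, let
\begin{equation*}
  \Psi(y)=p+y+\tfrac14\langle p,y\rangle y-\tfrac18\abs y^2p.
\end{equation*}
The quadratic part is a conformal Killing field, chosen so that
\begin{equation*}
  \Psi^*\bigl(e^{-\abs\x^2/4}\delta\bigr)=e^{-a^2/4}\bigl(\delta+O(\abs y^2)\bigr).
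\end{equation*}
Our neck at $p$ is the image under $\Psi$ of the catenoid $\abs{(y_1,y_2)}=\tau\cosh(y_3/\tau)$.

For $\rho\le2\tau^{1/2}$, the neck has defect $\abs\cH_0\le Cm\tau$. Indeed, the defect is a multiple of the mean curvature in the Gaussian metric. The metric error contributes $O(\abs y^2\abs A)=O(\tau)$. The Christoffel symbols contribute a smooth function of $(y,\nu)$ that vanishes when $y=0$ and, by reflection symmetry, when $y_3=0$ and $\nu$ is vertical. This function is $O(\abs{y_3}+\abs y\abs{(\nu_1,\nu_2)})=O(m\tau)$.

For $\rho$ comparable to $\tau^{1/2}$, the upper half of the neck is the graph of
\begin{equation*}
  \tau(1+\tfrac a4\xi_1)\log(2\rho/\tau)-\tfrac a8\tau\xi_1+O(m^C\tau^2).
\end{equation*}
Choose smooth radial functions $k_0,k_1$, supported in $r_1<r<r_0$ and depending smoothly on $a$, that solve $L_0k_i=0$ on a fixed annulus about $r=a_*$ and satisfy
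\begin{equation*}
  (k_0,k_0')(a)=(1,a/4),\qquad(k_1,k_1')(a)=(0,1).
\end{equation*}
By Lemma \ref{lem:green}(1) and the definitions of $\tau$ and $\mu_1$, the function
\begin{equation*}
  u_0=\tau(G-\mu_0k_0-\mu_1k_1)
\end{equation*}
agrees with the neck up to $O(m^C\tau\rho^{7/4})$ in this region. Let $S$ be the symmetric surface that consists of the necks for $\rho\le\tau^{1/2}$, of the graphs of $\pm u_0$ for $\rho\ge2\tau^{1/2}$, and of an interpolation by a cutoff function in between. We orient $S$ by the normal that points upward on the upper sheet.

Fix a transverse unit vector field $N$ on the catenoid of waist $1$ that is equivariant under its symmetries, lies on the same side as $\nu$, and is vertical outside radius $2$. Transfer $N$ to the necks, and extend it vertically to the rest of $S$. For a small symmetric function $w$ on $S$, let $\cN(w)$ be the defect of $S+wN$ divided by $\langle N,\nu\rangle$. Where $S$ is the graph of $u_0$, we have $\cN(w)=\cM(u_0+w)$. We need the equation only for $r\le2R_m$, so from now on we multiply the last term of \eqref{eq:graph} by a radial cutoff that equals $1$ for $r\le1/\tau$ and vanishes for $r\ge2/\tau$. We use the norms
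\begin{equation*}
  \norm f_0=\sup\rho^{1/2}\abs f_0,\qquad
  \norm w_2=\sup_{r\le5}\rho^{-3/2}\abs w_2+\sup_{r\ge4}\Bigl(\frac{\abs{\nabla w}}{\log r}+\abs{\nabla^2w}_0\Bigr).
\end{equation*}

The error on the necks is $O(m\tau)$, the interpolation error is $O(m^C\tau\rho^{-1/4})$, and the nonlinear term for $u_0$ is $O(m^C\tau^3\rho^{-4})$. Therefore
\begin{equation}\label{eq:error}
  \Bigl\lVert\cN(0)+\tau\textstyle\sum_i\mu_iL_0k_i\Bigr\rVert_0\le m^C\tau^{9/8}.
\end{equation}

\subsection{Correcting the approximate solution}
\begin{lemma}\label{lem:parametrix}
  There is a linear map $f\mapsto(w,\lambda_0,\lambda_1)$, defined on symmetric functions on $S$, such that $\norm w_2+\abs{\lambda_0}+\abs{\lambda_1}\le m^C\norm f_0$ and
  \begin{equation*}
    \Bigl\lVert\cN'(0)w-f-\textstyle\sum_i\lambda_iL_0k_i\Bigr\rVert_0\le m^C\tau^{1/16}\norm f_0.
  \end{equation*}
\end{lemma}
\begin{proof}
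  Normalize $\norm f_0=1$. Use a cutoff to write $f=f_{\mathrm{in}}+f_{\mathrm{out}}$, with the two terms supported in $\rho\le2\tau^{1/2}$ and $\rho\ge\tau^{1/2}$, respectively.

  On $\rho\le2\tau^{1/4}$, identify each neck region of $S$ with part of the catenoid. There, $\cN'(0)$ is the Jacobi operator of the catenoid conjugated by $\langle N,\nu\rangle$, up to a scale-invariant error $O(m^C\tau^{1/4})$. In conformal coordinates, the Jacobi operator is a multiple of $\partial_\sigma^2+\partial_\vartheta^2+2\sech^2\sigma$. It has a right inverse that respects the symmetries and, for every $\omega\in(1,2)$, takes data of size $\rho^{\omega-2}$ to solutions of size $C_\omega\rho^\omega$. One integrates the Fourier modes $0$ and $\pm1$ from the waist, and takes the unique solution of this growth in the other modes; see \cite{mp01}. Apply this inverse to $f_{\mathrm{in}}$ to obtain $w_{\mathrm{in}}$. Using $\omega=\frac32$ and $\omega=\frac54$,
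  \begin{equation*}
    \abs{w_{\mathrm{in}}}_2\le C\min(\rho^{3/2},\tau^{1/8}\rho^{5/4}).
  \end{equation*}
  Cutting off $w_{\mathrm{in}}$ at $\rho\sim\tau^{1/4}$ thus creates an error of norm $O(\tau^{1/16})$.

  Next, regard $f_{\mathrm{out}}$ as a function on the plane. If $\abs{f_{\mathrm{out}}}_0\le\rho^{\omega-2}$ with $\omega\in\{\frac32,\frac74\}$, then $L_0^{-1}f_{\mathrm{out}}$ has $C^{1,\omega-1}$ norm at most $m^C$ on $r\le6$. This holds for a truncated Newtonian potential of the part of $f_{\mathrm{out}}$ near the poles, and Lemma \ref{lem:plane} applies to what remains. Choose $\lambda_0,\lambda_1$ so that
  \begin{equation*}
    w_{\mathrm{out}}=L_0^{-1}f_{\mathrm{out}}+\lambda_0k_0+\lambda_1k_1
  \end{equation*}
  vanishes to first order at the poles. Two constants suffice by symmetry. Using both values of $\omega$ and Schauder estimates, for $r\le5$ we get
  \begin{equation*}
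    \abs{w_{\mathrm{out}}}_2\le m^C\min(\rho^{3/2},\tau^{-1/8}\rho^{7/4}),
  \end{equation*}
  and Lemma \ref{lem:plane} controls the region $r\ge4$. Cutting off $w_{\mathrm{out}}$ at $\rho\sim\tau^{3/4}$ creates an error of norm $O(m^C\tau^{1/16})$. Outside that radius, $\cN'(0)-L_0$ has operator norm $O(m^C\tau^{1/2})$. The sum of the two truncated functions is the required $w$.
\end{proof}

\begin{proposition}\label{prop:core}
  For all parameters $(a,\mu_0,h)$, there are a symmetric function $w$ and numbers $\lambda_0,\lambda_1$ such that
  \begin{equation}\label{eq:core}
    \cN(w)=h+\sum_i(\lambda_i-\tau\mu_i)L_0k_i,\qquad\norm w_2+\abs{\lambda_0}+\abs{\lambda_1}\le m^C\tau^{9/8}.
  \end{equation}
  The numbers $\lambda_i$ and the surface $S+wN$ depend continuously on the parameters, the latter in the $C^2_{\mathrm{loc}}$ topology.
\end{proposition}
\begin{proof}
  Let $Q(w)=\cN(w)-\cN(0)-\cN'(0)w$. For small $w$ and $\tilde w$,
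  \begin{equation*}
    \norm{Q(w)-Q(\tilde w)}_0\le m^C(\norm w_2+\norm{\tilde w}_2)\norm{w-\tilde w}_2.
  \end{equation*}
  For $r\le5$, this holds because $\rho\cN(w)$ is a smooth function of $(w/\rho,\nabla w,\rho\nabla^2w)$, which has size $\rho^{1/2}\norm w_2$. For $r\ge4$, only the last term of \eqref{eq:graph} contributes, and $\log r\le Cm$ on its support.

  Now take $(w,\lambda_0,\lambda_1)$ to be the image of an unknown $f$ under the map of Lemma \ref{lem:parametrix}. By \eqref{eq:error}, equation \eqref{eq:core} becomes a fixed point problem for a contraction of the ball $\norm f_0\le m^C\tau^{9/8}$. All choices can be made continuously in the parameters, so continuity follows from the uniqueness of the fixed point and the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{The solution far from the necks}
Let $u=u_0+w$, so that $\cM(u)=h$ for $r\ge3$. A bar denotes the mean over $\theta$. By Lemma \ref{lem:green}(3) and \eqref{eq:core}, for $R_m/2\le r\le2R_m$ we have
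\begin{equation}\label{eq:cone}
  \bar u=\varepsilon r\bigl(1+O(m^C\tau^{1/8})\bigr),\qquad\bar u'=\varepsilon\bigl(1+O(m^C\tau^{1/8})\bigr).
\end{equation}
So there is a unique $R$ in this range with $\bar u(R)=\pi/R$. It depends continuously on the parameters, and $R=(1+o(1))R_m$. We introduce the notation
\begin{equation}\label{eq:coords}
  \kappa=\frac2R,\qquad r=R+\kappa X,\qquad s=R\theta=\kappa Y,\qquad q(X,Y)=\frac{2u}{\pi\kappa}.
\end{equation}

\begin{proposition}\label{prop:far}
  On the region $\abs X\le5m^2$, the function $q-\bar q$ is negligible in $C^6$, and $q=1+\frac12\kappa^2X+O(\kappa^{11/5})$ in $C^6$.
\end{proposition}
\begin{proof}
  On $r\ge4$, the function $v=\partial_\theta u$ solves $\tilde Lv=\partial_\theta h$, where $\tilde L$ differs from $L_0$ by first and second order terms with coefficients $O(\tau)$. By symmetry, $v$ vanishes on the two sides of the sector $0\le\theta\le\pi/m$. It is small on $r=4$, and it is $o(r^2)$ at infinity. Let $\phi=\cos(m\theta/2-\pi/4)$, which is at least $1/\sqrt2$ on the sector. Then
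  \begin{equation*}
    L_0(r^\sigma\phi)=\Bigl(\frac{\sigma^2-m^2/4}{r^2}+\frac{1-\sigma}2\Bigr)r^\sigma\phi.
  \end{equation*}
  For $\sigma=2$ and $\sigma=-m/4$, replacing $L_0$ with $\tilde L$ changes the factor in parentheses by $O(\tau(m^2r^{-2}+1))$. Hence $\tilde L(r^2\phi)\le-\frac14r^2\phi$. Also, $\tilde L((4/r)^{m/4}\phi)$ is negative for $r^2\le m$, and it is at most $m(4/\sqrt m)^{m/4}$ for $r^2\ge m$. Therefore
  \begin{equation*}
    B=\bigl((4/r)^{m/4}+\eta r^2\bigr)\phi,\qquad\eta=m(4/\sqrt m)^{m/4}+\sup\abs{\partial_\theta h},
  \end{equation*}
  is positive and satisfies $\tilde LB<-\abs{\partial_\theta h}$. The maximum principle applied to $v/B$ gives $\abs v\le B$. So $v$ is negligible for $R/2\le r\le2R$.

  On balls of radius $\kappa$ in this annulus, the rescaled equation has coefficients of unit size. Interior estimates show that the derivatives of $v$ through order six are negligible as well, which proves the first claim. We have $\abs{\nabla^2u}\le m^C\tau$ by Lemma \ref{lem:green}(4) and \eqref{eq:core}. The same interior estimates, applied to $\nabla^2u$, then bound the derivatives of $q$ of orders two through six by $m^C\kappa^3$. Finally, $\bar q(0)=1$, and \eqref{eq:cone} gives $\bar q'=\frac12\kappa^2(1+O(m^C\kappa^{1/4}))$. The second claim follows, since every power of $m$ is $O(\kappa^{-1/20})$.
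\end{proof}

\section{A wavy rim}\label{sec:rim}
\subsection{The equation for the rim}
We complete \eqref{eq:coords} to coordinates $(X,Y,Z)$ by setting $z=\kappa qZ$. The two sheets $z=\pm u$ become the planes $Z=\pm\pi/2$. The Euclidean metric divided by $\kappa^2$, and the function $(\abs\x^2-R^2)/4$, become
\begin{equation*}
  \mathfrak g=dX^2+(1+\tfrac12\kappa^2X)^2dY^2+d(qZ)^2,\qquad\mathfrak f=X+\tfrac14\kappa^2(X^2+q^2Z^2).
\end{equation*}
In these terms, $\kappa\cH=d\mathfrak f(\nu)-H$, with $\nu$ and $H$ computed in the metric $\mathfrak g$. For a surface in this region, let
\begin{equation*}
  \cD_q=\kappa(\cH-\cH[u]),
\end{equation*}
where $\cH[u]$ is evaluated at the horizontal projection of the point. This is a function of the $2$-jet of a parametrization. It vanishes on the planes $Z=\pm\pi/2$, oriented away from each other, no matter what $q$ is. By Proposition \ref{prop:far}, on bounded sets of jets over $\abs X\le5m^2$,
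\begin{equation}\label{eq:jets}
  \cD_q=\cD^0+\kappa^2\cD^1+O(\kappa^{11/5})\quad\text{in }C^4.
\end{equation}
Here $\cD^0=\nu_X-H$ is the translator operator of the flat metric, and $\cD^1$ is the first variation of $d\mathfrak f(\nu)-H$ in the direction
\begin{equation}\label{eq:firstorder}
  \mathfrak g_1=X\,dY^2+X\,dZ^2+Z\,dX\,dZ,\qquad\mathfrak f_1=\tfrac14(X^2+Z^2).
\end{equation}
The term $\kappa\cH[u]$ does not contribute to $\cD^1$, because it is $O(\kappa^4)$ for the cone $q=1+\frac12\kappa^2X$. In particular, each term of \eqref{eq:jets} vanishes on the two planes.

The grim reaper $X=\log\cos Z$ solves $\cD^0=0$ and is asymptotic to these planes. We parametrize it by arclength $t$, displace it in the $X$ direction by a slowly varying function $b(s)$, and displace it along its normal by $\kappa^2V(t,Y)$. This gives the surface
\begin{equation}\label{eq:rim}
  \begin{aligned}
    X&=-\log\cosh t+b(\kappa Y)+\kappa^2V\sech t,\\
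    Z&=\arctan\sinh t+\kappa^2V\tanh t.
  \end{aligned}
\end{equation}
The linearization of $\cD^0$ at the grim reaper is
\begin{equation*}
  JV=\partial_t(\partial_tV+V\tanh t)+\partial_Y^2V.
\end{equation*}

For $k=0,2$, let $\cV_k$ be the space of functions $V(t,Y)$ that are even in $t$ and for which $V\sqrt{\cosh t}$ has finite $C^{k,\alpha}(\R^2)$ norm. Let $\cV_k^0$ be the subspace where $\int V\,dt=0$ for every $Y$. Let $\cB$ be the space of functions $b(s)$, normed by $\norm b_{C^2}$ plus the $C^\alpha$ seminorm of $Y\mapsto b''(\kappa Y)$. Primes denote $s$ derivatives.

Let $\chi(t)$ be an even cutoff that equals $1$ for $\abs t\le3m^2$ and vanishes for $\abs t\ge4m^2$. Evaluating $\cD_q$ on the surface \eqref{eq:rim}, we define
\begin{equation*}
  \cF_q\colon\cB\times\cV_2^0\to\cV_0,\qquad\cF_q(b,V)=\chi\kappa^{-2}\cD_q+(1-\chi)JV.
\end{equation*}
This is defined on any fixed bounded set once $m$ is large. A zero of $\cF_q$ gives a surface with $\cH=\cH[u]$ for $\abs t\le3m^2$.

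\begin{lemma}\label{lem:expansion}
  On bounded sets, $\cF_q-\cF_{\bar q}$ is negligible in $C^1$, and
  \begin{equation*}
    \cF_q(b,V)=JV+E(b)+o(1)\quad\text{in }C^2,
  \end{equation*}
  and likewise for $\cF_{\bar q}$. Here
  \begin{equation*}
    E(b)=\Bigl(b''-b'^2\tanh^2t+b\,(\tfrac32-\tanh^2t)\Bigr)\sech t+e_0(t)
  \end{equation*}
  for a fixed even function $e_0=O((1+\abs t)e^{-\abs t})$. With $c_0=\frac1\pi\int e_0\,dt$,
  \begin{equation}\label{eq:projection}
    \int E(b)\,dt=\pi\bigl(b''-\tfrac12b'^2+b+c_0\bigr).
  \end{equation}
\end{lemma}
\begin{proof}
  For a graph $X=\Phi(Y,Z)$ with $W^2=1+\abs{\nabla\Phi}^2$, we have
  \begin{equation*}
    \cD^0=W^{-3}(W^2\Delta\Phi-\Phi_i\Phi_j\Phi_{ij}+W^2).
  \end{equation*}
  For $\Phi=\log\cos Z+b(\kappa Y)$, this equals $\kappa^2W^{-3}(b''\sec^2Z-b'^2\tan^2Z)$, where $W^2=\sec^2Z+\kappa^2b'^2$. Since $\cos Z=\sech t$ and $\sin Z=\tanh t$ on this surface, we obtain the first two terms of $E$, with an error $O(\kappa^4\sech t)$. Adding the normal displacement changes $\cD^0$ by $\kappa^2JV$, with an error $O(\kappa^3)$ in $\cV_0$.

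  Let $e_0$ be the value of $\cD^1$ on the grim reaper. Translating by a constant $b$ adds $b(dY^2+dZ^2)$ to $\mathfrak g_1$, and it adds $bX/2$ and a constant to $\mathfrak f_1$. In the metric $dX^2+(1+\beta)(dY^2+dZ^2)$, with the weight function $(1+\beta/2)X$, the grim reaper has
  \begin{align*}
    d\mathfrak f(\nu)-H&=\frac{-(1+\beta)^{-1}\sec^2Z+(1+\beta/2)W_\beta^2}{W_\beta^3}\\
    &=\beta\,(\tfrac32-\sin^2Z)\cos Z+O(\beta^2),
  \end{align*}
  where $W_\beta^2=1+(1+\beta)^{-1}\tan^2Z$. This gives the remaining terms of $E$.

  It remains to check that the errors decay in $t$. The functions $\cD^1$, $\cD_q-\cD_{\bar q}$, and the remainder in \eqref{eq:jets} all vanish on the two planes. For $\abs t\ge1$, each is therefore a linear combination of $Z\mp\pi/2$ and its first two derivatives. The coefficients are $O(1+\abs X)$, negligible, and $O(\kappa^{11/5})$, respectively, in $C^3$. On the surface \eqref{eq:rim}, the $2$-jet of $Z\mp\pi/2$ does not depend on $b$ and has size $O(e^{-\abs t}+\kappa^2e^{-\abs t/2})$. So the remainder contributes $O(\kappa^{1/5})$ to $\cF_q$. The dependence of $\cD^1$ on $\kappa b'$, $\kappa^2b''$, and $\kappa^2V$ contributes $O(\kappa)$, and $(1-\chi)E$ is negligible. The same bounds hold for two derivatives in $(b,V)$.

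  Finally, \eqref{eq:projection} follows from $\int\sech t\,dt=\pi$ and $\int\tanh^2t\sech t\,dt=\pi/2$.
\end{proof}

\subsection{Two model problems}
\begin{lemma}\label{lem:J}
  The operator $J\colon\cV_2^0\to\cV_0^0$ is an isomorphism.
\end{lemma}
\begin{proof}
  Conjugation by $\sqrt{\cosh t}$ turns $J$ into $\partial_Y^2-\cS$, where $\cS=-\partial_t^2+\frac14-U$ and $U=\frac34\sech^2t$. The operator $\cS$ has ground state $\sech^{1/2}t$ with eigenvalue $0$, and its essential spectrum starts at $\frac14$. Let $\Pi$ be the orthogonal projection in $L^2(dt)$ onto the complement of the ground state. Then $\cS\ge c>0$ on the range of $\Pi$. The projection extends to bounded functions, and the condition $\int V\,dt=0$ becomes $\Pi\psi=\psi$.

  Given a bounded $f=\Pi f$, let $\psi_1$ be the bounded solution of $(\Delta-\frac14)\psi_1=f$, and let
  \begin{equation*}
    \psi_2(Y)=\int_\R(2\sqrt\cS)^{-1}e^{-\abs{Y-Y'}\sqrt\cS}\,\Pi(U\psi_1)(Y')\,dY'.
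  \end{equation*}
  Then $\psi_2$ is bounded in $L^2(dt)$ uniformly in $Y$, and $\psi=\Pi\psi_1+\psi_2$ solves $(\partial_Y^2-\cS)\psi=f$. Schauder estimates bound $\psi$ in $C^{2,\alpha}$. A bounded solution of the homogeneous equation satisfies $\psi=(\frac14-\Delta)^{-1}U\psi$, so it decays exponentially in $t$. If also $\psi=\Pi\psi$, then it is a bounded $L^2(dt)$-valued solution of $\psi_{YY}=\cS\psi$ with $\cS\ge c$, and hence it vanishes.
\end{proof}

\begin{lemma}\label{lem:ode}
  There is an interval $[P_1,P_2]\subset(2\pi,4\pi)$ and a smooth family of even solutions $b_P$ of
  \begin{equation*}
    b''-\tfrac12b'^2+b+c_0=0,\qquad P\in[P_1,P_2],
  \end{equation*}
  with minimal period $P$, one maximum per period, and oscillation less than $\frac12$. The linearization $K=\partial_s^2-b_P'\partial_s+1$ has the following properties on $P$-periodic functions.
  \begin{enumerate}
  \item Its kernel is spanned by $b_P'$, and its range is the orthogonal complement of $e^{-b_P}b_P'$. In particular, it is invertible on even functions.
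  \item For complex $\zeta$ with $0<\abs\zeta\le\frac12$, the operator $e^{-i\zeta s}Ke^{i\zeta s}$ has an inverse from $C^0$ to $C^2$ of norm at most $C\abs\zeta^{-2}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The function $y=b+c_0$ solves $y''+y=\frac12y'^2$. This equation is reversible, so the even solutions with small $y(0)=\delta>0$ are periodic. Expanding in $\delta$, we find
  \begin{equation*}
    y=\delta\cos\omega s+\delta^2\bigl(\tfrac14-\tfrac13\cos\omega s+\tfrac1{12}\cos2\omega s\bigr)+O(\delta^3),
  \end{equation*}
  and the resonant term at third order gives $1-\omega^2=\delta^2/12+O(\delta^3)$. So the period is the analytic function $P(\delta)=2\pi(1+\delta^2/24+\dotsb)$. We choose an interval of small positive $\delta$ on which $dP/d\delta>0$.

  The functions $y'$ and $\partial_\delta y$ solve $K\phi=0$. The first is periodic and odd, while
  \begin{equation*}
    \partial_\delta y(s+P)=\partial_\delta y(s)-\frac{dP}{d\delta}\,y'(s).
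  \end{equation*}
  Hence the monodromy matrix $M$ of $K$ is a nontrivial unipotent matrix. Since $K$ is self-adjoint in $L^2(e^{-b_P}ds)$, this gives (1). Statement (2) follows from variation of constants and the bound $\norm{(M-e^{i\zeta P})^{-1}}\le C\abs\zeta^{-2}$.
\end{proof}

\subsection{Solving the equation for the rim}
We call a positive integer $j$ \emph{admissible} if it is a multiple of $m$ and $2\pi R_m/j$ lies in the middle third of $[P_1,P_2]$. There are at least $cR_m/m$ admissible integers. For each of them, and for all values of the parameters, $P=2\pi R/j$ lies in $[P_1,P_2]$.

\begin{proposition}\label{prop:rim}
  For each admissible $j$, the equation $\cF_q(b,V)=0$ has a symmetric solution with $\norm{b-b_P}_\cB=o(1)$ and $\norm V_{\cV_2}\le C$. As a function of $(t,\theta)$, it depends continuously on $(a,\mu_0,h)$ in $C^2_{\mathrm{loc}}$.
\end{proposition}
\begin{proof}
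  \emph{Step 1: the averaged equation.} By \eqref{eq:projection}, $E(b_P)\in\cV_0^0$. So with $V_P=-J^{-1}E(b_P)$, the pair $(b_P,V_P)$ is a zero of $JV+E(b)$. The linearization there is
  \begin{equation*}
    \cA_0(\dot b,\dot V)=J\dot V+E'(b_P)\dot b.
  \end{equation*}
  To solve $\cA_0(\dot b,\dot V)=f$, we integrate in $t$ to get $\pi K\dot b=\int f\,dt$, and we then find $\dot V$ from Lemma \ref{lem:J}. The H\"older seminorm of $\dot b''$ is read off from the equation for $\dot b$. Thus $\cA_0$ has a uniformly bounded inverse on pairs that are even and $P$-periodic in $s$.

  By Lemma \ref{lem:expansion} and the contraction principle, $\cF_{\bar q}$ has a unique even $P$-periodic zero $U_*$ in a small fixed ball about $(b_P,V_P)$, and $U_*=(b_P,V_P)+o(1)$. Its linearization $\cA=\cF_{\bar q}'(U_*)$ is a differential operator with $P$-periodic coefficients, which differ from those of $\cA_0$ by $o(1)$.

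  \emph{Step 2: $\cA$ has an inverse of norm at most $CR^3$ on even $2\pi R$-periodic pairs.} For $\abs\zeta\le\frac12$, let $\cA(\zeta)=e^{-i\zeta s}\cA e^{i\zeta s}$, acting on all complex $P$-periodic pairs, and define $\cA_0(\zeta)$ likewise. These operators are holomorphic in $\zeta$, and they differ by $o(1)$. Conjugation changes $J$ by $O(\kappa)$ and preserves the condition $\int\dot V\,dt=0$. So Lemma \ref{lem:ode}(2) gives
  \begin{equation}\label{eq:A0}
    \norm{\cA_0(\zeta)^{-1}}\le C\abs\zeta^{-2}.
  \end{equation}
  We claim that the same bound holds for $\cA(\zeta)$. This is immediate when $\abs\zeta$ is bounded below.

  For small $\zeta$, let $e=b_P'(s)\sech t$ and $l(\dot b,\dot V)=\int_0^P\dot b\,b_P'\,ds$, and consider the bordered operator
  \begin{equation*}
    (U,\lambda)\mapsto\bigl(\cA(\zeta)U+\lambda e,\ l(U)\bigr).
  \end{equation*}
  By Lemma \ref{lem:ode}(1), it has a uniformly bounded inverse on a fixed disc $\abs\zeta\le\zeta_0$, and so does its analogue for $\cA_0$. Let $d(\zeta)$ be the $\lambda$ component of the preimage of $(0,1)$, and let $d_0(\zeta)$ be the analogous function for $\cA_0$. These functions are holomorphic, and $d-d_0=o(1)$. The operator $\cA(\zeta)$ is invertible exactly when $d(\zeta)\ne0$, and then $\norm{\cA(\zeta)^{-1}}\le C/\abs{d(\zeta)}$. Since $1/d_0=-l(\cA_0(\zeta)^{-1}e)$, the bound \eqref{eq:A0} gives $\abs{d_0}\ge c\abs\zeta^2$.

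  The reflection $s\mapsto-s$ conjugates $\cA(\zeta)$ to $\cA(-\zeta)$ and reverses the signs of $e$ and $l$. So $d$ is even, and likewise $d_0$. We have $d_0(0)=0$ by Lemma \ref{lem:ode}(1). We also have $d(0)=0$. Indeed, $\cF_{\bar q}$ commutes with translations in $s$, so all translates of $U_*$ are zeros. They converge to $U_*$ in norm as the shift tends to zero, because Step 1 also works with a larger H\"older exponent. So $U_*$ is not an isolated zero, and $\cA(0)$ is not invertible.

  Thus $(d-d_0)/\zeta^2$ is holomorphic. It is $o(1)$ on $\abs\zeta=\zeta_0$, and hence on the whole disc. It follows that $\abs d\ge\frac c2\abs\zeta^2$, which proves the claim.

  A function of period $2\pi R=jP$ is a sum of $j$ terms $e^{i\zeta s}f_\zeta$, where $f_\zeta$ is $P$-periodic, $\zeta\in R^{-1}\mathbb Z$, and $\abs\zeta\le\pi/P<\frac12$. Each term is an average of translates of the function with unimodular coefficients, so its norm is at most that of the function. For $\zeta\ne0$, we invert $\cA(\zeta)$ with norm at most $CR^2$. If the function is even, then so is $f_0$, and we invert $\cA(0)$ on it as in Step 1. Summing the $j\le R$ terms proves Step 2.

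  \emph{Step 3: the full equation.} Since $m$ divides $j$, the pair $U_*$ is symmetric, and $\cA^{-1}$ preserves symmetric pairs. By Lemma \ref{lem:expansion}, $\cF_q-\cF_{\bar q}$ is negligible in $C^1$, and the second derivative of $\cF_{\bar q}$ is bounded. Therefore $U\mapsto U-\cA^{-1}\cF_q(U)$ is a contraction of the ball of radius $R^{-4}$ about $U_*$ in the space of symmetric pairs. Its fixed point is the required solution. The data $R$ and $q$ depend continuously on the parameters, so uniqueness in Steps 1 and 3 gives continuity.
\end{proof}

\section{The closed self-shrinkers}\label{sec:closing}
\subsection{Joining the two parts}
Fix an admissible $j$, and let $(a,\mu_0,h)$ be given. For $-\frac52m^2\le X\le-\frac12m^2$, the rim from Proposition \ref{prop:rim} consists of two graphs $z=\pm\tilde u$, and $\cH[\tilde u]=\cH[u]$. By \eqref{eq:rim}, $\tilde u-u=O(e^{-\abs X/2})$. This difference solves a homogeneous linear elliptic equation, so interior estimates at scale $\kappa$ give
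\begin{equation*}
  \norm{\tilde u-u}_{C^{8,\alpha}}\le R^Ce^{-m^2/2}\quad\text{on }\Omega=\{-2m^2\le X\le-m^2\}.
\end{equation*}
Let $\hat u$ interpolate across $\Omega$ by a radial cutoff, with $\hat u=u$ near the inner boundary and $\hat u=\tilde u$ near the outer boundary. Let $\Sigma$ be the closed surface that consists of $S+wN$ inside $\Omega$, the graphs of $\pm\hat u$ over $\Omega$, and the rim outside $\Omega$. Define
\begin{equation*}
  h^\sharp=\sqrt{1+\abs{\nabla u}^2}\,\bigl(\cH[u]-\cH[\hat u]\bigr)\quad\text{on }\Omega.
\end{equation*}
This function vanishes near $\partial\Omega$, and we extend it by zero. Its $C^{6,\alpha}$ norm is at most $R^Ce^{-m^2/2}$, so $h^\sharp\in\cK$.

\begin{proposition}\label{prop:exist}
  For each admissible $j$, the parameters can be chosen so that $\Sigma$ is a self-shrinker.
\end{proposition}
\begin{proof}
  Let $\pi_I$ be the nearest point projection of $\R$ onto $[a_-,a_+]$. Since $\abs{\lambda_i}/\tau<1/m$, the map
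  \begin{equation*}
    (a,\mu_0,h)\mapsto\bigl(\pi_I(a+\mu_1(a)-\lambda_1/\tau),\ \lambda_0/\tau,\ h^\sharp\bigr)
  \end{equation*}
  sends the compact convex set $[a_-,a_+]\times[-\frac1m,\frac1m]\times\cK$ to itself. It is continuous by Propositions \ref{prop:core} and \ref{prop:rim}, together with interpolation for the higher derivatives. By Schauder's theorem, it has a fixed point.

  Because $\mu_1(a_\pm)=\mp1/m$, the fixed point has $a_-<a<a_+$. So $\lambda_i=\tau\mu_i$ for $i=0,1$, and \eqref{eq:core} reads $\cN(w)=h$. Since $h=h^\sharp$ is supported in $\Omega$, the defect of $\Sigma$ vanishes inside $\Omega$. It vanishes on the rim as well, where it equals $\cH[u]=0$. On $\Omega$, the equation $\cM(u)=h^\sharp$ says exactly that $\cH[\hat u]=0$. The surface is smooth by elliptic regularity.
\end{proof}

\subsection{Geometry of the examples}
Let $\Sigma_j$ be the self-shrinker given by Proposition \ref{prop:exist}.

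\begin{proposition}\label{prop:geometry}
  The surface $\Sigma_j$ is embedded and has genus $m$. It satisfies $F(\Sigma_j)=2+o(1)$ and $D(\Sigma_j)=(1+o(1))R_m$. Different values of $j$ give noncongruent surfaces.
\end{proposition}
\begin{proof}
  Over $\rho\le2\tau^{1/2}$, the surface is a small perturbation of $m$ disjoint catenoids, and it is embedded there. The rim is embedded because of the form \eqref{eq:rim}, and $\hat u>0$ on $\Omega$. For embeddedness, it remains to show that $u>0$ in between.

  Suppose that $r\le5$ and $\rho\ge\tau^{1/2}$. The logarithmic term in Lemma \ref{lem:green}(2) is at least $-(\frac12\gamma_*+o(1))m$. It is nonzero only within distance $1/m$ of the poles, where $\psi_\infty=\gamma_*+o(1)$. So $G\ge cm$, and hence $u\ge c\tau m$. Between $r=4$ and $\Omega$, the function $u$ is positive on the boundary and solves
  \begin{equation*}
    a^{ik}u_{ik}-\tfrac12x\cdot\nabla u+\tfrac12u=0,\qquad0<(a^{ik})\le I.
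  \end{equation*}
  The function $r^2$ is a strict supersolution for $r\ge4$, so $u>0$ by the maximum principle.

  The surface is a sphere with $m$ handles, and $D=R+O(\kappa)$. The necks and the rim have Gaussian area $o(1)$. The rest consists of two graphs with height and gradient $o(1)$, which cover all but a set of Gaussian area $o(1)$ in the plane. Hence $F=2+o(1)$.

  A congruence between closed self-shrinkers fixes the origin, which is the point to which they shrink. On the rim,
  \begin{equation*}
    \abs\x=R+\kappa\bigl(b_P(s)-\log\cosh t+o(1)\bigr).
  \end{equation*}
  So for a small fixed $\eta_0>0$, the set $\{\x\in\Sigma_j:\abs\x\ge D-\eta_0/D\}$ consists of $j$ nonempty clusters, one at each maximum of $b_P$. Each has diameter less than $1$, and their mutual distances exceed $4$. The number $j$ is therefore the largest number of points in this set at mutual distance at least $2$, which is a congruence invariant.
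\end{proof}

\section{Index bounds}\label{sec:index}
\subsection{The lower bound}
Dilation moves the whole rim outward, and it has eigenvalue $-1$. We show that long stretches of the rim can be moved independently at almost no extra cost. This agrees with \cite{bk20a}, where the Fourier modes that can be unstable on a torus of revolution extend up to roughly its maximum radius.

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Take $m=g$. By Proposition \ref{prop:geometry}, only the statements about eigenvalues remain. Since $LH=H$, for any Lipschitz function $\phi$ on $\Sigma_j$ we have
  \begin{equation}\label{eq:groundstate}
    \int H\phi\,(-L)(H\phi)\,e^{-\abs\x^2/4}=\int\bigl(\abs{\nabla\phi}^2-\phi^2\bigr)H^2e^{-\abs\x^2/4}.
  \end{equation}

  On the rim, $\kappa H=d\mathfrak f(\nu)$. As a function of the $1$-jet of the surface, this differs from its flat counterpart $\nu_X$ by $O(m^2\kappa^2)$ in $C^1$. On the planes $Z=\pm\pi/2$, it equals $\frac\kappa2(u-x\cdot\nabla u)/\sqrt{1+\abs{\nabla u}^2}$, which is $O(\kappa^{11/5})$ by Proposition \ref{prop:far}. Hence
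  \begin{equation*}
    \kappa H=(1+o(1))\sech t+O\bigl(\kappa^2e^{-\abs t/2}+\kappa^{11/5}\bigr).
  \end{equation*}
  Let $t_1=\frac{21}{10}\log(1/\kappa)$, which is $O(m)$. For $\abs t\le t_1$, we conclude that $\kappa H=(1+o(1))\sech t$. In this region, the induced metric is $(1+o(1))(\kappa^2dt^2+ds^2)$, and $e^{-\mathfrak f}=(1+o(1))e^{-b}\cosh t$. So the measure $H^2e^{-\abs\x^2/4}\,d\mu$ is a constant multiple of
  \begin{equation*}
    (1+o(1))\,e^{-b(s)}\sech t\,dt\,ds.
  \end{equation*}

  Let $\chi_1(t)$ equal $1$ for $\abs t\le t_1-1$, vanish for $\abs t\ge t_1$, and be linear in between. Let $\phi=\chi_1(t)T(\theta)$, where $T$ is a nonzero trigonometric polynomial of degree at most $\frac23\sqrt\eta\,R$. In the Rayleigh quotient, the $t$ derivative of $\phi$ contributes $O(\kappa^{-2}e^{-t_1})=O(\kappa^{1/10})$. The oscillation of $b$ is at most $\frac12+o(1)$, so the $s$ derivative contributes at most $2\cdot\frac49\eta$. By \eqref{eq:groundstate}, the Rayleigh quotient of $H\phi$ is at most $-1+\frac89\eta+o(1)$.

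  These functions form a space of dimension at least $\frac43\sqrt\eta\,R-1$, which exceeds $\sqrt\eta\,R_m+4$ for large $m$. The min-max principle gives the eigenvalue count, and the case $\eta=1$ gives $i(\Sigma_j)\ge R_m$.
\end{proof}

\subsection{The upper bound}
We use the following result of Ejiri and Micallef \cite[Theorem 1.1]{em08}. For a minimal immersion of a closed orientable surface of genus $g$ into a Riemannian manifold, the index of area exceeds the index of energy, taken in the induced conformal class, by at most $6g$.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
  Write $D=D(\Sigma)$. At a farthest point from the origin, $D/2=H\ge2/D$, so $D\ge2$. The energy in the Gaussian metric is $\frac12\int\abs{d\x}^2e^{-\abs\x^2/4}$, and $\abs{d\x}^2=2$ in the induced metric. Its second variation in the direction $V\colon\Sigma\to\R^3$ is
  \begin{multline*}
    \int\Bigl(\abs{dV}^2-\langle\x,V\rangle\langle d\x,dV\rangle+\tfrac14\langle\x,V\rangle^2-\tfrac12\abs V^2\Bigr)e^{-\abs\x^2/4}\\
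    \ge\frac12\int\bigl(\abs{dV}^2-2D^2\abs V^2\bigr)e^{-\abs\x^2/4}.
  \end{multline*}
  So the index of energy is at most three times the number of eigenvalues of $\Delta-\frac12\langle\x,\nabla\,\cdot\,\rangle$ below $2D^2$.

  Let $f=\abs\x^2/4$, so that $\Delta f=1-H^2\le1$. The negative of this operator is unitarily equivalent to $-\Delta+\frac14\abs{\nabla f}^2-\frac12\Delta f\ge-\Delta-\frac12$. It therefore suffices to count the eigenvalues of $\Delta$ below $3D^2$, and their number is at most $e^3\operatorname{tr}e^{\Delta/D^2}$.

  The dilated surface $D\Sigma$ has mean curvature at most $\frac12$. The Michael--Simon inequality \cite{ms73} and Nash's argument bound its heat kernel at time $1$ by an absolute constant. Hence $\operatorname{tr}e^{\Delta/D^2}\le CD^2\operatorname{Area}(\Sigma)$. Finally, $\operatorname{Area}(\Sigma)\le CD^2F(\Sigma)$, because the Gaussian area of $D^{-1}\Sigma$ is at most the entropy of $\Sigma$. The theorem now follows from the result of Ejiri and Micallef.
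\end{proof}

\section{Future work}\label{sec:future}
We close with three questions that our examples suggest and that we do not answer here.

\subsection{The exact growth in the genus} Is the index of every embedded self-shrinker of genus $g$ in $\R^3$ at most $e^{C(g+1)}$? In our construction, the rim lies at radius about $\tau^{-1/2}$, so a larger index by this mechanism would require sheets that are more than exponentially close.

\subsection{The exact growth in the radius} Theorems \ref{thm:main} and \ref{thm:upper} place the optimal power of $D$ between $1$ and $4$. The proof of the upper bound does not use the identity \eqref{eq:groundstate}, which shows that only waves of length at least about $2\pi$ along a rim are unstable. We expect the optimal power to be $1$.

\subsection{The threshold $-1$} The exponentially many unstable variations that we found have Rayleigh quotient no smaller than $-1$, the eigenvalue of dilation and of the explicit eigenfunctions in \cite{bk20a}. The eigenvalues below $-1$ describe perturbations that grow faster than a shift of the singular time. Is their number bounded linearly in the genus for embedded self-shrinkers? If so, the analogy with minimal surfaces in closed manifolds would hold for this part of the spectrum.

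\end{document}
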